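# Testing bipartiteness of dense graphs takes Θ(ε^{-3/2}) queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-sided tester for bipartiteness in the dense graph model that makes $O(\varepsilon^{-3/2})$ queries. This matches the lower bound of Bogdanov and Trevisan; the previous upper bound was $O(\varepsilon^{-2})$. The first step is a sampling theorem with relative error for dense constraint satisfaction problems. It proves a conjecture of Bogdanov and Li, and it reduces the sample complexity of $q$-colourability from $O(q\log q/\varepsilon)$ to $O(\log^2q/\varepsilon)$. The second step finds an odd cycle in the sample by random walks.

## 1. Introduction

All graphs are simple. Let $\beta(G)$ be the least number of edges whose removal makes $G$ bipartite. An $N$-vertex graph is *$\varepsilon$-far from bipartite* if $\beta(G)\ge\varepsilon N^2$. A tester may ask, adaptively, whether given pairs of vertices are edges. It must accept bipartite graphs and reject $\varepsilon$-far graphs, each with probability at least $3/4$. Its query complexity is the worst case over all graphs, as a function of $\varepsilon$.

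### Previous results

Goldreich, Goldwasser and Ron [12] introduced the problem and solved it with $\tilde O(\varepsilon^{-3})$ queries. Alon and Krivelevich [2] improved this to $\tilde O(\varepsilon^{-2})$, and a recent theorem of Xu [23] gives $O(\varepsilon^{-2})$. Bogdanov and Trevisan [8] proved that every tester needs $\Omega(\varepsilon^{-3/2})$ queries, and that every non-adaptive tester needs $\Omega(\varepsilon^{-2})$.

To my knowledge, no exponent below 2 was known for general graphs. Gonen and Ron [14] achieved $\tilde O(\varepsilon^{-3/2})$ when all degrees are $O(\varepsilon N)$. Bogdanov and Li [7] obtained some exponent below 2 assuming the following conjecture, which they proved for nearly regular graphs.

> **Conjecture (Bogdanov–Li).** If $G$ is $\varepsilon$-far from bipartite, then with probability $1/2$ the subgraph induced on $\tilde O(1/\varepsilon)$ random vertices is $\tilde\Omega(\varepsilon)$-far from bipartite.

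The optimal *additive* sampling theorems of Bender and Krauthgamer [4] and of Bei and Wu [3] give this conclusion with $O(\varepsilon^{-2})$ vertices.

### New results

Throughout, $C$ denotes an absolute constant that may change from line to line.

**Theorem 1.** *There is a tester for bipartiteness that makes $O(\varepsilon^{-3/2})$ queries and always accepts bipartite graphs. Hence, by [8], the query complexity of bipartiteness is $\Theta(\varepsilon^{-3/2})$.*

The first ingredient concerns general constraint problems. An instance consists of a set $V$ of $N$ variables, an alphabet $[q]$ with $q\ge2$, an arity $r\ge2$, and a cost $c_e:[q]^e\to[0,1]$ for each $r$-set $e\subseteq V$. For $S\subseteq V$ with $|S|\ge r$, put
$$\operatorname{val}(S)=\binom{|S|}{r}^{-1}\min_{y\in[q]^S}\sum_{e\subseteq S}c_e(y_e).$$

**Theorem 2.** *Let $r\le n\le N$ and $0<\delta\le1$. A uniformly random $n$-set $S\subseteq V$ satisfies*
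$$\mathbb E\,|\operatorname{val}(S)-\operatorname{val}(V)|\le\delta\operatorname{val}(V)+\frac{Cr^5\ln^2q}{\delta^3n}.$$

Applying this with $\delta/20$ and using Markov's inequality gives the following.

**Corollary 3.** *If $\operatorname{val}(V)\ge\varepsilon$ and $n\ge Cr^5\ln^2q/(\delta^4\varepsilon)$, then $\operatorname{val}(S)=(1\pm\delta)\operatorname{val}(V)$ with probability at least $0.9$.*

This has three consequences. In the first two, $r=2$ and the cost counts monochromatic edges.

* With $q=2$, it proves the Bogdanov–Li conjecture without any logarithmic factors.
* It shows that $O(\log^2q/\varepsilon)$ vertices suffice to test $q$-colourability. Earlier bounds were $\tilde O(q/\varepsilon)$ [6] and $O(q\log q/\varepsilon)$ [23]. Kushnir and Shapira proved a lower bound of $\Omega(\log q/\varepsilon)$; see [23].
* It shows that $O(r^5\log^2q/\varepsilon)$ variables suffice to test satisfiability. Earlier bounds were $\tilde O(r^3q/\varepsilon)$ [6] and $\tilde O(r^{12}\log^2q/\varepsilon^7)$ [5].

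The second ingredient is an algorithm to run on the sample.

**Theorem 4.** *There is an algorithm that makes $O(n^{3/2})$ adjacency queries to an $n$-vertex graph $H$ and, if $\beta(H)\ge3n$, finds an odd cycle with probability at least $0.9$.*

**Proof of Theorem 1.** Let $n=\lceil C/\varepsilon\rceil$. We may assume $N\ge n$. Otherwise, replace each vertex by $b$ non-adjacent copies. This preserves bipartiteness, and the new graph has $\beta\ge b^2\beta(G)$, as one sees by choosing a random copy of each vertex.

Choose a random $n$-set $S$, run the algorithm of Theorem 4 on $G[S]$, and reject if it finds an odd cycle. If $G$ is $\varepsilon$-far, then $\operatorname{val}(V)\ge2\varepsilon$. By Corollary 3, $\beta(G[S])\ge\varepsilon\binom n2\ge3n$ with probability at least $0.9$. So we reject with probability at least $0.8$. ∎

### Method and credits

One starting point for Theorem 2 is an idea of Naulet, Roy, Sharma and Veitch [19], who build on Veitch and Roy. A subsample of a sample is again a sample, so the exponent with which a statistic grows can be read off by resampling the one observed sample. They use this to estimate the tail-index of a graphex process. Two steps of our proof likewise compare samples of different sizes.

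* In Section 3, viewing a sample as a random half of a larger one shows that the growth exponent of the optimal cost is at most about $r$.
* In Section 2, we compare the entropies of bootstrap samples of sizes $m$ and $2m$. The defects from linear scaling telescope, which is why Theorem 2 has no factor $\log n$.

The proof of Theorem 2 also uses offset Rademacher averages [16], information bounds on selection bias [21], and greedy insertion [18]. The entropy telescoping was suggested by [1]. Symmetrization over a sample-dependent class appears in [4], and iteration over sample sizes in [3].

Random walks were first used to test bipartiteness, in bounded-degree graphs, by Goldreich and Ron [13]. Our analysis uses peeling as in [22], Nash's method for heat kernels [10], and the second-moment method for intersecting walks [17, 20]. We exploit the absence of parallel edges much as the flow algorithms of [11, 15] do. The main new estimate in this part is Proposition 9.

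## 2. An inequality from two bootstrap samples

Let $\Omega$ and $\Sigma$ be finite sets, and let $c_{i,a}:\Omega\times\Sigma\to[0,1]$ for $i\in[n]$ and $a\in[q]$. For $z\in\Sigma^\Omega$ define
$$f_i(z)=\min_{a\in[q]}\frac1{|\Omega|}\sum_{\omega\in\Omega}c_{i,a}(\omega,z_\omega).$$

**Proposition 5.** *Let $\xi$ be uniform on $\{\pm1\}^n$ and let $z$ be any function of $\xi$. For $0<\eta\le1$,*
$$\mathbb E\sum_i\xi_if_i(z)\le\eta\,\mathbb E\sum_if_i(z)+C\eta^{-3}\ln q\,\ln|\Sigma|.$$

A *bootstrap sample* of size $m$ is $R_m=((\omega_j,z_{\omega_j}))_{j\le m}$, where the $\omega_j$ are independent, uniform on $\Omega$, and independent of $\xi$. It gives the estimate
$$\hat f_i(R_m)=\min_a\frac1m\sum_{j\le m}c_{i,a}(\omega_j,z_{\omega_j}).$$
Fix an integer $K\ge4$. For $l\ge1$ put
$$s_l=2^{-l},\qquad m_l=K2^l,\qquad \varphi_l(x)=\min\{(x-s_l)_+,\,s_l\}.$$
Then $\sum_l\varphi_l(x)=x$ on $[0,1]$. We estimate the layer $\varphi_l(f_i)$ from a sample of size $m_l$.

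**Lemma 6.** *For every fixed $z$ and $i$,*
$$\sum_{l\ge1}\mathbb E\,\big|\varphi_l(\hat f_i(R_{m_l}))-\varphi_l(f_i(z))\big|\le20\sqrt{\frac{\ln q}{K}}\;f_i(z).$$

*Proof.* Let $b=f_i(z)$. If $b=0$, every estimate is $0$, so assume $b>0$. For $s\in[s_l,2s_l)$ write $m(s)=m_l$, so that $m(s)\,s\ge K$. The left side equals
$$\int_0^b\mathbb P\big(\hat f_i(R_{m(s)})\le s\big)\,ds+\int_b^1\mathbb P\big(\hat f_i(R_{m(s)})>s\big)\,ds.$$

In the first integral put $s=(1-u)b$. Each of the $q$ averages defining $\hat f_i$ has mean at least $b$, and $m(s)b\ge K$. By the Chernoff bound and a union bound, this integral is at most
$$b\int_0^1\min\{1,qe^{-Ku^2/2}\}\,du\le b\Big(\sqrt{2\ln q/K}+\sqrt{\pi/(2K)}\Big).$$

In the second integral put $s=b/u$, and use only an average whose mean is $b$. The Chernoff bound shows that the probability is at most $(ue^{1-u})^K$. Since $ue^{1-u}\le e^{-(1-u)^2/2}$ on $(0,1]$, this integral is at most
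$$b\int_0^1u^{-2}(ue^{1-u})^K\,du\le be^2\int_0^1e^{-(K-2)(1-u)^2/2}\,du\le be^2\sqrt{\pi/K}.$$
Add the two bounds and use $q\ge2$. ∎

*Proof of Proposition 5.* Let $\gamma=\eta/5$ and $K=\lceil400\gamma^{-2}\ln q\rceil$.

Fix $l$. Let $R,R'$ be two bootstrap samples of size $m_l$ from the same $z$, drawn with independent indices. Define
$$g_i(R)=\varphi_l(\hat f_i(R))\in[0,s_l],\qquad e_i(R)=\mathbb E[\xi_i\mid R]\in[-1,1],$$
$$F_l=\mathbb E\sum_i\varphi_l(f_i(z)),\qquad \Delta_l=\mathbb E\sum_i\big|g_i(R)-\varphi_l(f_i(z))\big|.$$
Replace $\varphi_l(f_i(z))$ by $g_i(R)$, condition on $R$, and then replace $g_i(R)$ by $g_i(R')$. This gives
$$\mathbb E\sum_i\xi_i\varphi_l(f_i(z))\le\mathbb E\langle e(R),g(R)\rangle+\Delta_l\le\mathbb E\langle e(R),g(R')\rangle+3\Delta_l.\tag{1}$$

Let $\lambda=2\gamma/s_l$. For a fixed vector $g\in[0,s_l]^n$, Jensen's inequality gives
$$\mathbb E\,e^{\lambda\langle e(R),g\rangle}\le\mathbb E\,e^{\lambda\langle\xi,g\rangle}\le e^{\lambda^2\|g\|_2^2/2}\le e^{\lambda\gamma\|g\|_1}.$$
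So $\Psi=\lambda\big(\langle e(R),g(R')\rangle-\gamma\|g(R')\|_1\big)$ satisfies $\mathbb Ee^\Psi\le1$ under the product of the laws of $R$ and $R'$. By the variational formula for relative entropy, its mean under their joint law is at most the mutual information $I_l=I(R;R')$. Also $\mathbb E\|g(R')\|_1\le F_l+\Delta_l$. Hence (1) gives
$$\mathbb E\sum_i\xi_i\varphi_l(f_i(z))\le\gamma F_l+4\Delta_l+\frac{s_lI_l}{2\gamma}.\tag{2}$$

The entropy of $R_m$ is $m\ln|\Omega|+\psi(m)$, where $0\le\psi(m)\le m\ln|\Sigma|$. The pair $(R,R')$ is itself a bootstrap sample, of size $2m_l=m_{l+1}$. Therefore $I_l=2\psi(m_l)-\psi(m_{l+1})$, and
$$\sum_ls_lI_l=2K\sum_l\Big(\frac{\psi(m_l)}{m_l}-\frac{\psi(m_{l+1})}{m_{l+1}}\Big)\le2K\ln|\Sigma|.$$

Let $F=\sum_lF_l=\mathbb E\sum_if_i(z)$. Lemma 6 gives $\sum_l\Delta_l\le\gamma F$. Summing (2) over $l$ yields the bound $5\gamma F+K\gamma^{-1}\ln|\Sigma|$, as required. ∎

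## 3. Proof of Theorem 2

We may assume $n\ge2r^2$, since otherwise the claimed bound exceeds $1$. Write $\theta=\operatorname{val}(V)$.

### Sampling with replacement

For $x\in V^r$ and $y\in[q]^r$, let $c(x;y)$ be the cost of giving the variables $x_1,\dots,x_r$ the labels $y_1,\dots,y_r$. Set it to $0$ if a variable is repeated. Let $X_1,X_2,\dots$ be independent and uniform on $V$. For $k\ge n$ put
$$M_k=\binom kr^{-1}\min_{y\in[q]^k}\sum_{I\subseteq[k],\,|I|=r}c(X_I;y_I),\qquad\mu_k=\mathbb EM_k.$$
Let $\kappa\ge1/2$ be the probability that $X_1,\dots,X_r$ are distinct. We claim that
$$\mu_k\le\kappa\theta,\qquad\liminf_{k\to\infty}\mu_k\ge\kappa\theta,\qquad\mu_n\le\kappa\,\mathbb E\operatorname{val}(S).\tag{3}$$

For the first bound, use an optimal labelling of $V$.

For the second, suppose that each variable occurs at least $\nu\ge1$ times among $X_1,\dots,X_k$. Given $y\in[q]^k$, label each variable as an independently chosen random occurrence of it is labelled. Averaging over these choices gives $\binom krM_k\ge\nu^r\binom Nr\theta$. By the law of large numbers we can take $\nu/k\to1/N$ almost surely. Now apply Fatou's lemma.

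For the third, extend $\{X_1,\dots,X_n\}$ by random elements to an $n$-set $S$, which is then uniform. By symmetry, given $S$, each $X_I$ has distinct entries with probability $\kappa$, and in that case it is a uniform $r$-tuple of distinct elements of $S$. Now use an optimal labelling of $S$.

### Adding one variable

Fix $k\ge n$. Let $y$ be an optimal labelling of $X_1,\dots,X_k$, chosen by a deterministic rule. Let $\Omega$ be the family of $(r-1)$-subsets of $[k]$, and for $x\in V$ put
$$f(x)=\min_{a\in[q]}\frac1{|\Omega|}\sum_{J\in\Omega}c(X_J,x;\,y_J,a).$$
Labelling $X_{k+1}$ greedily gives
$$M_{k+1}\le M_k+\frac r{k+1}\big(f(X_{k+1})-M_k\big).\tag{4}$$
Choosing $a=y_i$ in $f(X_i)$, and noting that terms with $i\in J$ vanish, gives
$$\frac1k\sum_{i\le k}f(X_i)\le\frac{r\binom kr}{k\binom k{r-1}}\,M_k\le M_k.\tag{5}$$

To compare the new variable with the old ones, generate the sample as a random half of a larger one. Take independent uniform $X_i^+,X_i^-\in V$ and independent uniform signs $\xi_i$, for $i\le k$. Set $X_i=X_i^{\xi_i}$ and $X_i'=X_i^{-\xi_i}$. Then $X'$ is independent of $X$, so $\mathbb Ef(X_i')=\mathbb Ef(X_{k+1})$. Moreover,
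$$\sum_i\big(f(X_i')-f(X_i)\big)=\sum_i\xi_if(X_i^-)+\sum_i(-\xi_i)f(X_i^+).$$

Condition on all the $X_i^\pm$. Then $z_J=((\xi_j,y_j))_{j\in J}$ is a function of $\xi$, with values in an alphabet of size $(2q)^{r-1}$. The pair $(J,z_J)$ determines $(X_J,y_J)$. So Proposition 5 applies to each sum on the right, and
$$\mathbb E\sum_i\big(f(X_i')-f(X_i)\big)\le\eta\,\mathbb E\sum_i\big(f(X_i')+f(X_i)\big)+C\eta^{-3}r\ln^2q.$$
For $\eta\le1/2$, this and (5) give
$$\mathbb Ef(X_{k+1})\le(1+4\eta)\mu_k+\frac{Cr\ln^2q}{\eta^3k}.$$
By (4) and $\mu_k\le\theta$,
$$\mu_{k+1}-\mu_k\le\frac{4r\eta\theta}{k}+\frac{Cr^2\ln^2q}{\eta^3k^2}.$$

Take $\eta=\frac{\delta}{80r}(n/k)^{1/4}$ and sum over $k\ge n$, using $\sum_{k\ge n}k^{-5/4}\le5n^{-1/4}$. Together with (3) and $\kappa\ge1/2$, this gives
$$\theta-\mathbb E\operatorname{val}(S)\le\frac{\delta\theta}2+\frac{Cr^5\ln^2q}{\delta^3n}.\tag{6}$$

### Fluctuations

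Let $Z$ be the average cost on $S$ of a fixed optimal labelling of $V$. Then $Z\ge\operatorname{val}(S)$ and $\mathbb EZ=\theta$.

Two independent random $r$-subsets of $S$ intersect with probability at most $r^2/n$, and given this event each is still uniform in $V$. Given that they are disjoint, they form a uniform disjoint pair in $V$. Hence
$$\mathbb EZ^2\le\frac{r^2\theta}n+\frac{\theta^2}{1-r^2/N}\le\theta^2+\frac{3r^2\theta}n.$$
It follows that
$$\mathbb E|Z-\theta|\le\sqrt{3r^2\theta/n}\le\frac{\delta\theta}2+\frac{3r^2}{2\delta n}.$$
Finally, $|\operatorname{val}(S)-\theta|\le(Z-\operatorname{val}(S))+|Z-\theta|$. Take expectations and apply (6). ∎

## 4. Cores and their spectrum

Let $H$ be a graph on a set $U$ of $n$ vertices. For $h\ge1$, call $\Gamma\subseteq U$ an *$h$-core* if
$$\sum_{uv\in E(H[\Gamma])}|f(u)+f(v)|\ge h\sum_{v\in\Gamma}|f(v)|\qquad\text{for all }f:\Gamma\to\{-1,0,1\}.\tag{7}$$
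The empty set is an $h$-core. A nonempty $h$-core induces a graph of minimum degree at least $h$.

**Lemma 7.** *If $\beta(H)\ge3n$, there are $h$-cores $\Gamma_h$, for $h=1,2,4,\dots$, with $\sum_hh|\Gamma_h|\ge n$.*

*Proof.* Start with $\Gamma=U$ and $h=1$. While some $f$ violates (7), colour its support by the sign of $f$ and delete the support from $\Gamma$. When no such $f$ exists, set $\Gamma_h=\Gamma$, double $h$, and continue. Eventually every vertex is coloured.

Charge each monochromatic edge to the first step that deletes one of its ends. At that step it contributes at least $1$ to the left side of (7), which is less than $h$ times the number of deleted vertices. Vertices deleted at parameter $2h$ belong to $\Gamma_h$. Hence $\beta(H)\le n+\sum_h2h|\Gamma_h|$. ∎

For the rest of this section, fix a nonempty $h$-core $\Gamma$ and work in $H[\Gamma]$. Write $d_v$ for its degrees and $Q$ for its signless Laplacian, the sum of its degree and adjacency matrices. Thus
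$$\langle f,Qf\rangle=\sum_{uv}(f(u)+f(v))^2.$$

**Lemma 8.** *If $f:\Gamma\to\mathbb R$ has $\|f\|_1\le1$, and $0<\rho\le1/4$, then*
$$\|f\|_2^2\le\frac{384}{h\rho}\langle f,Qf\rangle+\frac{140\rho^{3/2}}{\sqrt h}\sum_{v:\,d_v\ge h/(256\rho)}\frac{|f(v)|}{\sqrt{d_v}}.$$

*Proof.* Write $a_v=|f(v)|$ and $\ell(uv)=|f(u)+f(v)|$, so that $|a_u-a_v|\le\ell(uv)$. For a level $s>0$ let $M(s)=\#\{v:a_v\ge s\}$. Then
$$\|f\|_2^2=\int_0^\infty2sM(s)\,ds,\qquad sM(s)\le1.\tag{8}$$

Let $f_s=\operatorname{sign}(f)\,\mathbf 1_{\{|f|\ge s\}}$. Call an edge $uv$ *cut* at level $s$ if $f_s(u)+f_s(v)\ne0$. By (7), at least $hM(s)/2$ edges are cut. If $uv$ is cut, then $s$ or $-s$ lies between $f(u)$ and $-f(v)$. So both $a_u$ and $a_v$ are within $\ell(uv)$ of $s$.

For $j=1,2$ let $W_j(s)=\{v:|a_v-s|\le j\rho s\}$. Call an edge $e$ *long* at level $s$ if $\ell(e)>\rho s$ and some end $v$ has $|a_v-s|\le\ell(e)$. Two facts follow.

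* Every cut edge is long or has both ends in $W_1(s)$.
* Every edge from $W_1(s)$ to the complement of $W_2(s)$ is long.

Let $b(s)$ be the number of long edges. An edge $e$ is long on a set of levels of measure at most $4\ell(e)$, all below $\ell(e)/\rho$. Therefore
$$\int_0^\infty s\,b(s)\,ds\le\frac4\rho\langle f,Qf\rangle.$$
We split the levels with $M(s)\ge1$ into three types and bound their contributions to (8).

*Type I: $b(s)\ge hM(s)/24$.* By the last display, these levels contribute at most $192\langle f,Qf\rangle/(h\rho)$.

*Type II: $|W_2(s)|\ge32\rho M(s)$.* These levels contribute at most
$$\frac1{16\rho}\sum_v\int_{a_v/(1+2\rho)}^{a_v/(1-2\rho)}s\,ds=\frac{\|f\|_2^2}{4(1-4\rho^2)^2}\le\frac{\|f\|_2^2}2.$$

*Type III: all other levels.* Fix one, drop $s$ from the notation, and put
$$Y=\{v\in W_1:\ h/(256\rho)\le d_v\le64\rho M\}.$$
Since $|W_2|<32\rho M$, the vertices of $W_1$ of degree below $h/(256\rho)$ meet at most $hM/8$ edges. A vertex of $W_1$ of degree above $64\rho M$ sends more than half of its edges outside $W_2$. Those edges are long, so such vertices meet at most $2b$ edges in total.

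The number of cut edges inside $Y$ is therefore at least
$$\frac{hM}2-b-2b-\frac{hM}8\ge\frac{hM}4.$$
Because the graph is simple, $|Y|\ge\sqrt{hM/2}$. Thus $\sum_{v\in Y}d_v^{-1/2}\ge\sqrt{h/(128\rho)}$, and
$$2sM(s)\le2\le2\sqrt{128\rho/h}\sum_{v\in W_1(s):\,d_v\ge h/(256\rho)}d_v^{-1/2}.$$
A vertex $v$ lies in $W_1(s)$ for a set of levels of measure $2\rho a_v/(1-\rho^2)\le3\rho a_v$. So type III contributes at most
$$\frac{70\rho^{3/2}}{\sqrt h}\sum_{v:\,d_v\ge h/(256\rho)}\frac{a_v}{\sqrt{d_v}}.$$
Add the three contributions and move the second to the left side. ∎

**Proposition 9.** *The matrix $Q$ is positive definite, and $\operatorname{Tr}Q^{-2}\le C|\Gamma|/h^2$.*

*Proof.* If $f\ne0$ and $\langle f,Qf\rangle=0$, then $\operatorname{sign}(f)$ violates (7). So $Q$ is positive definite.

Let $\mathcal L$ be the ordinary Laplacian of $H[\Gamma]$. The entries of $nI-\mathcal L$ are the absolute values of those of $nI-Q$. Expanding the exponential shows that $|e^{-tQ}(x,y)|\le e^{-t\mathcal L}(x,y)$. Hence every row and column of $e^{-tQ}$ has $\ell^1$ norm at most $1$.

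For $t\ge3072/h$, apply Lemma 8 with $\rho=768/(ht)$ to each column of $e^{-tQ}$, and sum. For smaller $t$, use $\operatorname{Tr}e^{-2tQ}\le|\Gamma|$. For all $t>0$ we obtain
$$\operatorname{Tr}e^{-2tQ}\le\frac t2\operatorname{Tr}(Qe^{-2tQ})+|\Gamma|\,\mathbf 1_{\{t<3072/h\}}+\frac{C}{h^2t^{3/2}}\sum_v\frac{\mathbf 1_{\{t\le Cd_v/h^2\}}}{\sqrt{d_v}}.$$
Multiply by $t$ and integrate. For $\lambda>0$,
$$\int_0^\infty te^{-2t\lambda}\,dt=\int_0^\infty t^2\lambda e^{-2t\lambda}\,dt=\frac1{4\lambda^2}.$$
In the last term, integrating $t^{-1/2}$ gives $C\sqrt{d_v}/h$, so the degrees cancel. Thus
$$\tfrac14\operatorname{Tr}Q^{-2}\le\tfrac18\operatorname{Tr}Q^{-2}+C|\Gamma|h^{-2}+C|\Gamma|h^{-3}.$$
Since $h\ge1$, the claim follows. ∎

## 5. Random walks

A *$T$-walk* on $H$ runs in continuous time. At each ring of a Poisson clock of rate $n$, it picks a uniform vertex of $U$ and moves there if that vertex is adjacent to the current one. It stops at an independent exponential time with mean $T$. It makes at most $nT$ queries in expectation. Its *trace* is the graph formed by the edges it traverses.

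Let $A$ and $D$ be the adjacency and degree matrices of $H$. Before stopping, the walk has the symmetric generator $A-D$, so it is reversible for the uniform distribution. Define
$$g_T=(T^{-1}I+D-A)^{-1},\qquad\tilde g_T=(T^{-1}I+D+A)^{-1}.$$

Let $L(y)$ be the time the walk spends at $y$. Let $\tilde L(y)$ be the same time, counted negatively whenever the number of moves so far is odd. For a walk started at $x$, conditioning on the first move gives
$$\mathbb E_xL(y)=g_T(x,y),\qquad\mathbb E_x\tilde L(y)=\tilde g_T(x,y).$$
The Markov property gives
$$\mathbb E_x[L(y)L(z)]=g_T(x,y)g_T(y,z)+g_T(x,z)g_T(z,y).\tag{9}$$

For $B\subseteq U$ put $\mathcal G_T(B)=\sum_{x,y\in B}g_T(x,y)$. The eigenvalues of $g_T$ are $1/(T^{-1}+\lambda)$, where $\lambda\ge0$ ranges over the eigenvalues of $D-A$. The constant vector has eigenvalue $T$. Hence
$$T|B|^2/n\le\mathcal G_T(B)\le T|B|,\qquad\mathcal G_T(B)\le2\,\mathcal G_{T/2}(B).\tag{10}$$

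Proposition 9 controls $\tilde g_T$ on a core $\Gamma$, even though the walk may leave $\Gamma$. For a vector $\phi$ supported on $\Gamma$,
$$\langle\phi,\tilde g_T\phi\rangle=\max_f\big(2\langle\phi,f\rangle-\langle f,\tilde g_T^{-1}f\rangle\big)\le\max_f\big(2\langle\phi,f\rangle-\langle f|_\Gamma,Qf|_\Gamma\rangle\big)=\langle\phi,Q^{-1}\phi\rangle.$$
So the $\Gamma\times\Gamma$ block of $\tilde g_T$ lies between $0$ and $Q^{-1}$ in the semidefinite order. Comparing eigenvalues shows that every $h$-core satisfies
$$\sum_{x,y\in\Gamma}\tilde g_T(x,y)^2\le C|\Gamma|/h^2\qquad\text{for all }T>0.\tag{11}$$

Call a vertex $x$ *$T$-good* if, with probability at least $1/64$, the union of the traces of two independent $T$-walks from $x$ contains an odd cycle. Otherwise call it *$T$-bad*.

**Lemma 10.** *Let $B$ be a set of $T$-bad vertices such that $\sum_{y\in B}\tilde g_T(x,y)^2\le J$ for every $x\in B$. Then $\mathcal G_T(B)\le\sqrt{2J}\,|B|^{3/2}$.*

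*Proof.* Assume $B\neq\emptyset$. Let $\Lambda$ be the largest eigenvalue of the nonnegative symmetric matrix $P=(g_T(x,y)^2)_{x,y\in B}$. Choose a corresponding eigenvector $w\ge0$ and a vertex $x$ with $w_x=\max w=1$.

Run two independent $T$-walks from $x$, marking the second by primes. Put
$$Z=\sum_{y\in B}w_yL(y)L'(y),\qquad\tilde Z=\sum_{y\in B}w_y\tilde L(y)\tilde L'(y).$$
Then $\mathbb EZ=\Lambda$ and $\mathbb E\tilde Z\le J$. By (9),
$$\mathbb EZ^2\le4\sum_{y,z\in B}w_yw_zP(x,y)P(y,z)=4\Lambda\sum_{y\in B}P(x,y)w_y^2\le4\Lambda^2.$$

Let $O$ be the event that the union of the traces contains an odd cycle. Outside $O$, all visits of both walks to a given vertex have the same parity, so $\tilde Z=Z$. Always $|\tilde Z|\le Z$. Since $x$ is bad, the Cauchy–Schwarz inequality gives
$$\Lambda-J\le2\,\mathbb E[Z\mathbf 1_O]\le4\Lambda\sqrt{\mathbb P(O)}\le\Lambda/2.$$
Thus $\Lambda\le2J$, and
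$$\mathcal G_T(B)^2\le|B|^2\sum_{y,z\in B}P(y,z)\le|B|^3\Lambda\le2J|B|^3.\qquad∎$$

Let $p(T)$ be the probability that the trace of a single $T$-walk, started at a uniform vertex, contains an odd cycle.

**Lemma 11.** *If $B$ is a nonempty set of $T$-good vertices, then*
$$p(T)\ge\frac{T|B|^2}{2^{13}\,n\,\mathcal G_T(B)}.$$

*Proof.* Let $Y=\sum_{y\in B}L(y)$. The rows of $g_T$ sum to $T$, so $\mathbb EY=T|B|/n$. By (9), $\mathbb EY^2=2T\,\mathcal G_T(B)/n$.

Let $O$ be the event that the trace contains an odd cycle, and let $(X_t)$ be the walk without stopping. Then
$$\mathbb E[Y\mathbf 1_O]=\int_0^\infty\!\!\int_0^\infty\frac{e^{-(s+t)/T}}{T}\,\mathbb P\big(X_s\in B,\text{ and the trace on }[0,s+t]\text{ has an odd cycle}\big)\,ds\,dt.$$
The vertex $X_s$ is uniform. Given $X_s=y$, the reversed past and the future are independent walks from $y$. The weight in the integral is $T$ times the joint density of two independent exponential times with mean $T$. Since every $y\in B$ is good,
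$$\mathbb E[Y\mathbf 1_O]\ge\frac{T|B|}{64n}.$$
Now use $\mathbb P(O)\ge(\mathbb E[Y\mathbf 1_O])^2/\mathbb EY^2$. ∎

## 6. Proof of Theorem 4

Let $a\ge1$ be a large absolute constant. The constants $C$ below do not depend on $a$. Put
$$T_j=a\sqrt n\,2^{-j},\qquad N_j=\lceil a\,2^{7j/8}\rceil,$$
and let $j^*$ be the first index with $T_{j^*}\le1/(200n)$.

**The algorithm.** For each $j=0,\dots,j^*$, run $N_j$ independent $T_j$-walks from uniform starting vertices. Report an odd cycle if some trace contains one.

The expected number of queries is at most $n\sum_jN_jT_j\le Ca^2n^{3/2}$. We abort when the number of queries reaches 20 times this bound, which happens with probability at most $0.05$.

It suffices to show that $N_jp(T_j)>3$ for some $j$. The algorithm then succeeds with probability at least $1-e^{-3}-0.05>0.9$. Suppose that there is no such $j$, so that
$$p(T_j)\le3a^{-1}2^{-7j/8}\qquad(0\le j\le j^*).\tag{12}$$
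We show that all cores are then too small.

Let $\Gamma$ be a nonempty $h$-core with $h=2^k$, and let $m=\min\{2k,j^*\}$. Sum (11) over $T=T_0,\dots,T_m$ and apply Markov's inequality. This gives a set $\Gamma'\subseteq\Gamma$ with $|\Gamma'|\ge|\Gamma|/2$ such that
$$\sum_{y\in\Gamma}\tilde g_{T_j}(x,y)^2\le J:=\frac{C(k+1)}{h^2}\qquad(x\in\Gamma',\ 0\le j\le m).$$
The following sets cover $\Gamma'$.

**(i) The set $B$ of $T_0$-bad vertices of $\Gamma'$.** By (10) and Lemma 10, $T_0|B|^2/n\le\sqrt{2J}\,|B|^{3/2}$. Hence
$$|B|\le2Jn/a^2.$$

**(ii) For $j<m$, the set $B_j$ of vertices of $\Gamma'$ that are $T_j$-good and $T_{j+1}$-bad.** By (10) and Lemma 10,
$$\mathcal G_{T_j}(B_j)\le2\,\mathcal G_{T_{j+1}}(B_j)\le2\sqrt{2J}\,|B_j|^{3/2}.$$
Lemma 11 and (12) then give
$$|B_j|\le CJn^2\big(p(T_j)/T_j\big)^2\le CJn\,2^{j/4}/a^4.$$
Since $m\le2k$, these sets have total size at most $CJn\sqrt h/a^4$.

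**(iii) The set $B_m$ of $T_m$-good vertices of $\Gamma'$.** If $m=j^*$, this set is empty, because two $T_m$-walks make a move with probability at most $2nT_m<1/64$. Otherwise $m=2k$, and Lemma 11, (10) and (12) give
$$|B_m|\le2^{13}\,n\,p(T_m)\le Cn\,h^{-7/4}/a.$$

Adding these bounds and multiplying by $h=2^k$ gives
$$h|\Gamma|\le\frac{Cn}{a}\,(k+1)\,2^{-k/2}.$$
Apply this to the cores of Lemma 7 and sum over $k$. We get $n\le\sum_hh|\Gamma_h|\le Cn/a$, which is false for large $a$. This proves Theorem 4 and completes the proof of Theorem 1. ∎

## 7. What remains open

We have not optimized the dependence on $\delta$ and $r$ in Theorem 2. For additive error and fixed alphabets, the theorems of [3, 4] are stronger. For $q$-colourability, a factor $\log q$ remains between Corollary 3 and the lower bound of Kushnir and Shapira, which they conjecture to be tight.
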